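\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\m}{{\bf m}}
\newcommand{\uf}{\underline{f}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[$F$-thresholds and asymptotic cohomology in characteristic $0$]
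{$F$-thresholds and asymptotic cohomology in characteristic $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a variety of dimension $d$ in characteristic $0$, the
cohomology of the Koszul complexes on powers of sections, twisted by powers of
line bundles, is asymptotic to a continuous homogeneous function of degree $d$.
In particular $\lim h^i(X,L^N)/N^d$ exists for every line bundle $L$ on a
projective variety $X$ and every $i$. The ideals $(f_1^N,\ldots,f_r^N)$ then
define a Hilbert-Kunz multiplicity and a density function in characteristic
$0$, in every dimension, and the same method gives an $F$-threshold.

We also show that the $F$-thresholds of the reductions mod $p$ of a
$\Z$-algebra need not converge as $p\to\infty$. This happens for the maximal
ideal of a three dimensional normal hypersurface and, in higher dimension, for
the diagonal $F$-threshold.
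\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Noetherian ring of characteristic $p>0$, and let $\mathfrak a$ and
$J$ be proper ideals with $\mathfrak a\subseteq\sqrt J$. The $F$-threshold of
$\mathfrak a$ at $J$ is
$$c^J(\mathfrak a)=\lim_{e\to\infty}
\max\{n\mid \mathfrak a^n\nsubseteq J^{[p^e]}\}/p^e.$$
It was introduced in [MTW], and the limit was shown to exist in general in
[DNP]. Like the Hilbert-Kunz multiplicity $e_{HK}(J)$ of [Mo], it measures the
growth of the Frobenius powers of $J$. We are concerned with the following

\vspace{5pt}
{\bf Question}.\quad What becomes of these invariants in characteristic $0$?
\vspace{5pt}

There are two natural ways to look for an answer. The first is to reduce mod $p$
and let $p\to\infty$. For polynomial rings this leads to the jumping numbers of
multiplier ideals ([HY], [MTW]). Trivedi and Watanabe [TrW] proved that
$c^I_\infty(\m)=\lim_p c^{I_p}(\m_p)$ exists for a graded ideal $I$ of finite
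colength in a two dimensional standard graded domain $(R,\m)$. Trivedi [T1]
showed that, for $p\gg0$, the threshold $c^{I_p}(\m_p)$ either equals this limit
or has $p$ in its denominator. Recently Rodr\'{\i}guez-Villalobos and Schwede
[RS] identified the limit for parameter ideals in a Kawamata log terminal ring.

The second way is to stay in characteristic $0$, fix generators $f_1,\ldots,f_r$
of the ideal, and replace its Frobenius powers by the ideals
$(f_1^N,\ldots,f_r^N)$. This was considered in [BLM], in connection with the
computation of Gessel and Monsky [GM] for diagonal hypersurfaces. These ideals
do not form a graded family, so the usual theorems on the existence of limits do
not apply to them.

The same difficulty is well known in geometry. For a line bundle $L$ on a complex
projective variety $X$ of dimension $d$, K\"uronya [K] defined
$$\widehat h^i(X,L)=\limsup_{N\to\infty}\frac{h^i(X,L^N)}{N^d/d!}.$$
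For $i=0$ this is the volume of $L$, and the upper limit is a limit (Example
11.4.7 of [L]). Whether this is so for all $i$ is a question left open in [K].

Our main theorem establishes all these characteristic $0$ limits at once.
Throughout, $k$ is an algebraically closed field of characteristic $0$ and
varieties are integral. Let $L_1,\ldots,L_t$ be line bundles on a scheme $U$, let
$0\le r\le t$, and let $s_j\in H^0(U,L_j)$ for $1\le j\le r$. For
$v=(n_1,\ldots,n_r;m_1,\ldots,m_t)$ in $\Lambda=\Z_{\ge0}^r\times\Z^t$ we
consider the twisted Koszul complex
\begin{equation}\label{eK}
K_v=\bigotimes_{j=1}^r\Big[L_j^{-n_j}\xrightarrow{\ s_j^{n_j}\ }\sO_U\Big]
\otimes L_1^{m_1}\otimes\cdots\otimes L_t^{m_t},
\end{equation}
placed in degrees $-r,\ldots,0$. We write $|v|=\sum n_j+\sum|m_j|$ and
$\|v\|=1+|v|$.

\begin{thm}\label{t1}
Let $U$ be a quasi-projective variety of dimension $d\ge1$ over $k$. Assume that
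the sections $s_j$ are nonzero and that their common zero scheme (which is $U$ if
$r=0$) is proper over $k$. Then for every $i$ there is a continuous function
$\varphi^i$ on $\R_{\ge0}^r\times\R^t$, homogeneous of degree $d$, such that
$$\dim\HH^i(U,K_v)=\varphi^i(v)+o(\|v\|^d)\quad\mbox{as}\quad\|v\|\to\infty.$$
Moreover there is a constant $C$ such that
$\dim\HH^i(U,K_v)\ge\varphi^i(v)-C\|v\|^{d-1}$ for all $v\in\Lambda$.
\end{thm}

The case $r=0$ answers the question on $\widehat h^i$. It also answers, for
ideals of smooth projective varieties, the question of Dao and Monta\~no [DM]
whether the normalized lengths of the local cohomology modules of the powers of
an ideal converge. For $H^0_{\m}$ this is a theorem of [CHST].

\begin{cor}\label{c1}
\begin{enumerate}
\item For a line bundle $L$ on a projective variety $X$ of dimension $d$ over
$k$, the limit $\lim_{N}h^i(X,L^N)/N^d$ exists for every $i$.
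\item Let $I\subset S=k[x_0,\ldots,x_n]$ be the ideal of a smooth closed
subvariety $Y\subsetneq\PP^n$. Then
$\lim_N\ell\big(H^i_{\m}(S/I^N)\big)/N^{n+1}$ exists for $1\le i\le\dim Y$.
\end{enumerate}
\end{cor}

We return to rings. For a sequence $\uf=f_1,\ldots,f_r$ of nonzero elements we
put $I_N=(f_1^N,\ldots,f_r^N)$. A subscript $s$ denotes the reduction at a closed
point $s$ of a fixed suitable model (see Section 2).

\begin{thm}\label{t2}
\begin{enumerate}
\item Let $(R,\m)$ be the local ring of a closed point on a variety of dimension
$d\ge1$ over $k$, and let $\uf$ generate an $\m$-primary ideal. Then the limit
$e(\uf)=\lim_N\ell(R/I_N)/N^d$ exists.
\item Let $(R,\m)$ be a standard graded domain of dimension $d\ge2$ over $k$, and
let $\uf$ be homogeneous and generate an $\m$-primary ideal. Then the limit
$$c(\uf)=\lim_{N\to\infty}\max\{n\mid\m^n\nsubseteq I_N\}/N$$
exists. The functions $x\mapsto\ell(R/I_N)_{\lfloor xN\rfloor}/N^{d-1}$ converge
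uniformly on $[0,\infty)$ to a compactly supported continuous function with
integral $e(\uf)$.
\item In the respective situations, for all $N\ge1$ and all $s$,
$$e_{HK}(I_{N,s})/N^d\ \ge\ e(\uf)\quad\mbox{and}\quad
c^{I_{N,s}}(\m_s)/N\ \ge\ c(\uf).$$
Given $\epsilon>0$, for each $N\gg0$ the two sides differ by less than $\epsilon$
for all $s$ in a dense open set (depending on $N$).
\end{enumerate}
\end{thm}

The idea of the proof is as follows. In characteristic $p$ the complex $K_{pv}$
is the Frobenius pull back of $K_v$. We show that its cohomology is $p^d$ times
that of $K_v$, up to an error $Cp^d\|v\|^{d-1}$ in which $C$ does not depend on
$p$. As $K_{pv}$ also exists in characteristic $0$, semicontinuity turns this
into an inequality in characteristic $0$, one for each large prime $p$. The
ratios of consecutive primes tend to $1$, and this lets these inequalities take
the place of subadditivity.

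Estimates uniform in $p$ are known for Hilbert-Kunz functions ([T2], [Sm]), and
Proposition~\ref{p1} is a cohomological form of them. Vanishing theorems were
transferred from characteristic $p$ to characteristic $0$ in a similar way by
Arapura [A] and Totaro [To].

\vspace{5pt}

Next we consider the first way, that is, the limit over primes. We show that it
fails in dimension three.

\begin{thm}\label{t3}
Let $g\in\Z[x,y,z]$ be a cubic form, monic in $z$, which defines a smooth plane
curve $E$ over $\Q$. Let $p$ be a prime for which the reduction $E_p$ is smooth.
\begin{enumerate}
\item Let $R=\Z[x,y,z,w]/(g)$, $\m=(x,y,z,w)$ and $J=(x,y,w^b-z^2)$, where
$b\ge3$. Then
$$c^{J_p}(\m_p)=\begin{cases}2b&\mbox{if $E_p$ is ordinary,}\\
b+2&\mbox{if $E_p$ is supersingular.}\end{cases}$$
\item For each $a\ge3$ there is a finitely generated domain $R\supset\Z$, with an
ideal $\m$ such that $R/\m=\Z$, for which, when $p\gg0$,
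$$c^{\m_p}(\m_p)=\begin{cases}8a-3&\mbox{if $E_p$ is ordinary,}\\
7a-1&\mbox{if $E_p$ is supersingular.}\end{cases}$$
\end{enumerate}
\end{thm}

For $g=x^3+y^3+z^3$ the two cases are $p\equiv1$ and $p\equiv2\pmod 3$. Hence
neither sequence converges, and the oscillation can be arbitrarily large.

The invariants in Theorem~\ref{t2} depend on the generators $\uf$
(Remark~\ref{r1}). We do not decide whether $c^{I_p}(\m_p)$ converges when $R$ is
standard graded and $I$ is a graded ideal; the ideal $J$ in Theorem~\ref{t3} is
homogeneous only for a nonstandard grading.

Section 2 contains the required facts on reduction mod $p$. Theorem~\ref{t1},
Corollary~\ref{c1} and Theorem~\ref{t2} are proved in Section 3, and
Theorem~\ref{t3} in Section 4.

\section{Preliminaries}

\begin{notations}\label{n1}
A {\em Koszul datum} on a quasi-projective scheme $U$ over a field consists of
line bundles $L_1,\ldots,L_t$ and sections $s_1,\ldots,s_r$ as in (\ref{eK}),
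whose common zero scheme $Z$ is proper. Here the sections are allowed to be zero.
For a coherent sheaf $\sG$ on $U$ we write
$$h^i(v,\sG)=\dim\HH^i(U,K_v\otimes\sG),\qquad h^i(v)=h^i(v,\sO_U).$$
The cohomology sheaves of $K_v\otimes\sG$ are coherent and supported on $Z$, so
these numbers are finite. They vanish unless $-r\le i\le\dim U$. Since the terms
of $K_v$ are locally free, a short exact sequence of sheaves gives a long exact
sequence of the spaces $\HH^i(U,K_v\otimes-)$.
\end{notations}

Any finite collection of schemes, sheaves and maps of finite type over $k$ is
obtained by base change from a {\em model} over a finitely generated subring
$A\subset k$. After inverting a nonzero element of $A$ we may assume that given
coherent sheaves are $A$-flat, that given proper schemes are proper over $A$, and
that given varieties have geometrically integral fibers. A closed point
$s\in\Spec A$ has a finite residue field $\kappa(s)$. By Chevalley's theorem,
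every dense open subset of $\Spec A$ contains closed points of every sufficiently
large residue characteristic.

For a model of a Koszul datum we always assume that $U_A$ is flat and $Z_A$ is
proper over $A$. We write $h^i_s(v,\sG)$ for the number computed on the fiber
over $s$.

\begin{lemma}\label{l1}
Let $\sG_A$ be an $A$-flat model of $\sG$. Then $h^i_s(v,\sG)\ge h^i(v,\sG)$ for
all $i$, $v$ and $s$. For fixed $v$, equality holds for all $s$ in a dense open
subset of $\Spec A$.
\end{lemma}
\begin{proof}
The total \v{C}ech complex of $K_{v,A}\otimes\sG_A$, for a finite affine cover of
$U_A$, is a bounded complex of flat $A$-modules which computes the
hypercohomology after every base change. Its cohomology is finitely generated, as
$Z_A$ is proper over $A$. By Lemmas 1 and 2 in Section 5 of [Mu] it can be
replaced, compatibly with base change, by a bounded complex of finitely generated
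projective modules. The ranks of the differentials of this complex are lower
semicontinuous on $\Spec A$.
\end{proof}

The next lemma is due to Hochster and Huneke (Section 6 of [HH]).

\begin{lemma}\label{l2}
Let $P$ be a polynomial ring over a perfect field of characteristic $p$, and let
$R\supseteq P$ be a module finite domain. Let $b_1,\ldots,b_n\in R$ be a basis of
the fraction field of $R$ over that of $P$, and suppose that
$\delta=\det(\Tr(b_ib_j))\in P$ is nonzero. Then for every $q=p^e$ the map
$R\otimes_PP^{1/q}\to R^{1/q}$ is injective, and $\delta$ kills its cokernel.
\end{lemma}
\begin{proof}
As $\delta\ne0$, the extension of fraction fields is separable. So the map is
generically an isomorphism, and it is injective because its source is $R$-free.
Write $u\in R^{1/q}$ as $\sum u_ib_i$, with $u_i$ in the fraction field of
$P^{1/q}$. The traces $\Tr(ub_j)$ lie in the normal ring $P^{1/q}$. Hence
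$\delta u_i\in P^{1/q}$, by Cramer's rule.
\end{proof}

Finally we recall that, for a finitely generated graded module $M$ over a
standard graded ring, $\reg M=\sup\{n+j\mid H^j_{\m}(M)_n\ne0\}$. The module $M$
is generated in degrees $\le\reg M$. For an exact sequence
$0\to M'\to M\to M''\to0$ one has
\begin{equation}\label{ereg}
\reg M''\le\max\{\reg M,\reg M'-1\},\quad
\reg M'\le\max\{\reg M,\reg M''+1\}.
\end{equation}

\section{Existence of limits in characteristic $0$}

We begin with a bound on the growth of $h^i$.

\begin{lemma}\label{l3}
Consider a Koszul datum on a quasi-projective scheme $U$ over $k$.
\begin{enumerate}
\item If the support of $\sG$ has dimension $\le e$, then there is a constant $C$
such that $h^i(v,\sG)\le C\|v\|^e$ for all $i$ and $v$.
\item If $U$ is a variety of dimension $e\ge1$ and all $s_j\ne0$, then there is a
constant $C$ such that, for all $i$, $v$ and $v'$,
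$$|h^i(v)-h^i(v')|\le C\,|v-v'|\,(\|v\|+\|v'\|)^{e-1}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $e$, for all Koszul data at once. For $e=0$ we have
$h^i(v,\sG)\le2^r\dim H^0(U,\sG)$. Let $e\ge1$ and assume Assertion (1) for
$e-1$.

For Assertion (2) it is enough to treat the case where $v'$ is obtained from $v$
by adding $1$ to one coordinate. Suppose that this coordinate is $m_j$. Write
$L_j=\sO(H_1-H_2)$ with effective Cartier divisors $H_1$ and $H_2$. We have exact
sequences
$$0\to\sO(-H_2)\to\sO_U\to\sO_{H_2}\to0,\qquad
0\to\sO(-H_2)\to L_j\to L_j|_{H_1}\to0.$$
By induction, both $h^i(v)$ and $h^i(v')=h^i(v,L_j)$ differ from
$h^i(v,\sO(-H_2))$ by $O(\|v\|^{e-1})$.

Suppose that the coordinate is $n_j$. Let $H$ be the Cartier divisor defined by
$s_j$, and let $K'$ be the complex (\ref{eK}) with the $j$-th bracket omitted.
The factorization $s_j^{n_j+1}=s_j\cdot s_j^{n_j}$ gives a distinguished triangle
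$$K_v\otimes L_j^{-1}\longrightarrow K_{v'}\longrightarrow
K'\otimes\sO_H\xrightarrow{+1}.$$
The remaining sections form a Koszul datum on $H$, so the last term has
hypercohomology of dimension $O(\|v\|^{e-1})$. The first term is compared with
$K_v$ by the previous case. This proves Assertion (2).

For Assertion (1), represent $\sG$ by a graded module and take a graded prime
filtration. This reduces us to $\sG=\sO_Y(m)$, for a closed subvariety
$Y\subseteq U$ of dimension $e$. We replace $U$ by $Y$ and add $\sO(1)$ to the
list of line bundles, so that we may take $\sG=\sO_U$. If some $s_j$ is zero,
then the $j$-th bracket in (\ref{eK}) is acyclic for $n_j=0$ and is
$\sO_U\oplus L_j^{-n_j}[1]$ for $n_j>0$. Moreover omitting $s_j$ does not change
$Z$. So we may assume that all $s_j\ne0$, and then we apply Assertion (2) with
$v'=0$.
\end{proof}

\begin{notations}\label{n2}
Let $U$ be as in Theorem~\ref{t1}. Let $X$ be a projective closure of $U$, and
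let $R$ be its homogeneous coordinate ring, which is a standard graded domain of
dimension $d+1$. There is no loss in assuming that $\sO(1)$ is one of the $L_j$.
Choose a Noether normalization $P=k[x_0,\ldots,x_d]\subseteq R$ by linear forms,
and homogeneous $b_1,\ldots,b_n\in R$ which form a basis of the fraction field of
$R$ over that of $P$. Put
$$c=x_0\det(\Tr(b_ib_j)),\qquad \bar R=R/cR,\qquad Y=U\cap\Proj\bar R.$$
Then $c$ is a nonzero form and $\dim Y\le d-1$.

We fix a model over $A$ such that $\sO_{Y_A}$ is $A$-flat and, for every $s$,
\begin{enumerate}
\item $R_s$ is a domain which is module finite over its subring $P_s$, the $b_i$
remain a basis, and $c_s$ is nonzero and is given by the same formula;
\item $R_s$ has the Hilbert function of $R$, and $\reg R_s\le\rho:=\reg R$.
\end{enumerate}
For (2) one spreads out a minimal graded free resolution of $R$ over $P$ and uses
generic freeness.
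\end{notations}

\begin{prop}\label{p1}
There is a constant $C$ with the following property. For every $v\in\Lambda$
there is a dense open set $W_v\subseteq\Spec A$ such that
$$\left|\frac{h^i_s(qv)}{q^d}-h^i(v)\right|\le C\|v\|^{d-1}$$
for all $i$, all closed points $s\in W_v$ and all powers $q$ of the
characteristic of $\kappa(s)$.
\end{prop}
\begin{proof}
In this proof a constant is a number independent of $v$, $s$ and $q=p^e$.

Let $F$ be the absolute Frobenius of $U_s$. Then $F^{e*}K_v\simeq K_{qv}$. As
$\kappa(s)$ is perfect, the projection formula gives
\begin{equation}\label{e1}
h^i_s(qv)=h^i_s(v,F^e_*\sO_{U_s}).
\end{equation}
The ring $R_s^{1/q}$ is graded by $\frac1q\Z$. Let $M$ be the sum of its
components of integer degree. Thus $M_n=(R_{s,qn})^{1/q}$, and the associated
sheaf $\widetilde M$ on $U_s$ is $F^e_*\sO_{U_s}$. The corresponding part of
$P_s^{1/q}$ is free over $P_s$ on the monomials $x^{\alpha/q}$ with
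$0\le\alpha_i<q$ and $q\mid\sum\alpha_i$. There are $q^d$ such monomials, and
their degrees are at most $d$. So Lemma~\ref{l2} gives an exact sequence of
graded modules
\begin{equation}\label{e2}
0\longrightarrow\bigoplus_{j=0}^dR_s(-j)^{\oplus a_j}\longrightarrow M
\longrightarrow Q\longrightarrow0,\qquad\sum_ja_j=q^d,\qquad c_sQ=0.
\end{equation}

\noindent{\bf Claim}.\quad There are constants $\rho_l$, $C_l$ and exact
sequences of graded $\bar R_s$-modules
$$0\longrightarrow Q_{l+1}\longrightarrow G_l\longrightarrow Q_l
\longrightarrow0\qquad(l\ge0),\qquad Q_0=Q,$$
such that $G_l$ is a direct sum of at most $C_lq^d$ modules $\bar R_s(-n)$ with
$0\le n\le\rho_l$.

\vspace{5pt}

\noindent\underline{Proof of the claim}:\quad We show inductively that the module
$Q_l$ lives in degrees $\ge0$ and satisfies
\begin{equation}\label{e3}
\reg Q_l\le\rho_l,\qquad\sum_{n\le\rho_l}\dim(Q_l)_n\le C_lq^d.
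\end{equation}
As a group, $H^j_{\m}(M)_n$ is $H^j_{\m}(R_s)_{qn}$, which is zero for $n>\rho$.
Hence $\reg M\le\rho_0:=\rho+d+1$, and $\reg Q\le\rho_0$ by (\ref{e2}) and
(\ref{ereg}). The component of $Q$ of degree $n$ has dimension at most
$\dim R_{qn}$, and the Hilbert polynomial of $R$ has degree $d$. This gives
(\ref{e3}) for $l=0$.

Assume (\ref{e3}) for $l$. The natural map
$$G_l:=\bigoplus_{n=0}^{\rho_l}\bar R_s(-n)\otimes_{\kappa(s)}(Q_l)_n
\longrightarrow Q_l$$
is surjective, and $\rank G_l\le C_lq^d$. Let $Q_{l+1}$ be its kernel. Since
$\reg\bar R_s\le\rho+\deg c$, we get from (\ref{ereg}) that
$\reg Q_{l+1}\le\rho_{l+1}:=\rho_l+\rho+\deg c+1$. Since $Q_{l+1}\subseteq G_l$,
we can take $C_{l+1}=C_l\sum_{n\le\rho_{l+1}}\dim R_n$. This proves the claim.

\vspace{5pt}

Given $v$, by Lemma~\ref{l1} we can choose $W_v$ so that for $s\in W_v$ the
finitely many numbers
$$h^i_s(v,\sO_U(-j))\quad(0\le j\le d),\qquad
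h^i_s(v,\sO_Y(-n))\quad(0\le n\le\rho_{d+r})$$
are equal to their values in characteristic $0$. By Lemma~\ref{l3} there is a
constant $C'$ such that the former are within $C'\|v\|^{d-1}$ of $h^i(v)$, and
the latter are at most $C'\|v\|^{d-1}$.

Recall that $h^i_s(v,-)$ vanishes unless $-r\le i\le d$. Therefore the sequences
in the claim give, for every $i$,
$$h^i_s(v,\widetilde Q)\le\sum_{l=0}^{d+r}h^{i+l}_s(v,\widetilde{G_l})
\le C'\Big(\sum_{l=0}^{d+r}C_l\Big)q^d\|v\|^{d-1}.$$
By (\ref{e1}) and (\ref{e2}),
$$\Big|h^i_s(qv)-\sum_{j=0}^da_j\,h^i_s(v,\sO_U(-j))\Big|
\le h^{i-1}_s(v,\widetilde Q)+h^i_s(v,\widetilde Q).$$
As $\sum a_j=q^d$, the proposition follows.
\end{proof}

\noindent\underline{Proof of Theorem \ref{t1}}:\quad Let $v\in\Lambda$. For every
sufficiently large prime $p$, the set $W_v$ has a closed point $s$ of residue
characteristic $p$. The inequality in Lemma~\ref{l1} holds for all $s$ and all
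elements of $\Lambda$, and in particular for $pv$. Together with
Proposition~\ref{p1} it gives
\begin{equation}\label{e4}
h^i(pv)\le h^i_s(pv)\le p^d\big(h^i(v)+C\|v\|^{d-1}\big)
\quad\mbox{for all primes}\quad p\ge p_0(v).
\end{equation}
The two outer terms belong to characteristic $0$.

Fix $v$ and $N\ge1$. For a large integer $N'$, let $p$ be the least prime such
that $pN\ge N'$. By the prime number theorem $pN/N'\to1$ as $N'\to\infty$. So
Lemma~\ref{l3}~(2) gives $h^i(N'v)=h^i(pNv)+o(N'^d)$. Applying (\ref{e4}) to
$Nv$, we get
$$\limsup_{N'\to\infty}\frac{h^i(N'v)}{N'^d}
\le\frac{h^i(Nv)}{N^d}+\frac{C\|v\|^{d-1}}{N}.$$
We now take the lower limit over $N$, and conclude that
$\varphi^i(v):=\lim_Nh^i(Nv)/N^d$ exists. The case $N=1$ of the same inequality
is the last assertion of the theorem.

We have $\varphi^i(Nv)=N^d\varphi^i(v)$ and, by Lemma~\ref{l3}~(2),
$$|\varphi^i(v)-\varphi^i(v')|\le C|v-v'|(|v|+|v'|)^{d-1}.$$
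Hence $\varphi^i$ extends to a continuous homogeneous function on
$\R^r_{\ge0}\times\R^t$ which satisfies the same inequality.

It remains to see that the convergence is uniform. Fix $0<\epsilon<1$. For $|v|$
large put $N=\lfloor\epsilon|v|\rfloor$, and let $u\in\Lambda$ be obtained by
rounding down the coordinates of $v/N$. Then $u$ lies in a finite set which
depends only on $\epsilon$, so $h^i(Nu)=\varphi^i(Nu)+o(|v|^d)$. Also
$|v-Nu|\le(r+t)\epsilon|v|$. The two Lipschitz estimates now give
$$\limsup_{|v|\to\infty}|h^i(v)-\varphi^i(v)|/|v|^d\le C''\epsilon,$$
with $C''$ independent of $\epsilon$. This proves the theorem.\hfill$\Box$

\vspace{5pt}

\noindent\underline{Proof of Corollary \ref{c1}}:\quad Assertion (1) is the case
$r=0$, $t=1$ of the theorem.

For Assertion (2), let $\pi:U\to\PP^n$ be the blow up of $Y$, with exceptional
divisor $E$, and let $H$ be the pull back of a hyperplane. As $Y$ is smooth,
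$R\pi_*\sO(-NE)=\sI_Y^N$. So for $1\le i\le\dim Y$,
$$H^i_{\m}(S/I^N)_j=H^i(\PP^n,\sI_Y^N(j))=H^i(U,\sO(jH-NE)).$$
The regularity of $I^N$ is bounded by a linear function of $N$ ([CHT]), so there
is an integer $\beta$ such that this space is zero for $j>\beta N$. For $j<0$ it
equals $H^{i-1}(\PP^n,(\sO/\sI_Y^N)(j))$. This is zero by the Kodaira vanishing
theorem for thickenings ([BBLSZ]), which says that
$H^l(\PP^n,(\sO/\sI_Y^N)(j))=0$ for smooth $Y$, $l<\dim Y$ and $j<0$. Applying
Theorem~\ref{t1} to $L_1=\sO(H)$ and $L_2=\sO(-E)$, we get
$$\frac{\ell(H^i_{\m}(S/I^N))}{N^{n+1}}
=\frac1N\sum_{j=0}^{\beta N}\varphi^i(j/N,1)+o(1)
\longrightarrow\int_0^\beta\varphi^i(x,1)\,dx.$$
This proves the corollary.\hfill$\Box$

\vspace{5pt}

\noindent\underline{Proof of Theorem \ref{t2}}:\quad {\em The multiplicity}. Let
$U$ be an affine neighbourhood of the point, on which the $f_j$ are regular and
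have no other common zero. We choose the model so that this remains true in every
fiber. Take $L_j=\sO_U$, $s_j=f_j$ and $v=(1,\ldots,1;0,\ldots,0)$. Then
$h^0(Nv)=\ell(R/I_N)$, so $e(\uf)=\varphi^0(v)$ exists. We have
$e_{HK}(I_{N,s})=\lim_qh^0_s(qNv)/q^d$. By Lemma~\ref{l1} this is at least
$N^de(\uf)$ for all $s$. By Proposition~\ref{p1} it is at most
$\ell(R/I_N)+O(N^{d-1})$ for $s\in W_{Nv}$. This proves (1), and (3) for
$e(\uf)$.

\vspace{5pt}

{\em The threshold}. Let $R$ be graded, and let $\m$ be generated by $\mu$ linear
forms. Then $\nu(N):=\max\{n\mid\m^n\nsubseteq I_N\}$ is the top degree of
$R/I_N$, and it is nondecreasing in $N$. Let $\nu_s(N)$ be the same number for
$R_s$. The graded components of $R_A/I_{N,A}$ are finitely generated $A$-modules.
Hence $\nu_s(N)\ge\nu(N)$ for all $s$, with equality on a dense open set $W_N$.

Let $s\in W_N$. A monomial of degree $q(\nu(N)+\mu)$ in $\mu$ variables is
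divisible by the $q$-th power of a monomial of degree $\nu(N)+1$. Therefore
\begin{equation}\label{e5}
\nu(qN)\le\nu_s(qN)<q(\nu(N)+\mu).
\end{equation}
Taking for $q$ the least prime with $qN\ge N'$, we get as before
$$\limsup_{N'\to\infty}\nu(N')/N'\le(\nu(N)+\mu)/N\quad\mbox{for all }N.$$
So $c(\uf)$ exists. Now $c^{I_{N,s}}(\m_s)=\lim_q\nu_s(qN)/q$ is at least
$Nc(\uf)$ for all $s$, and by (\ref{e5}) it is at most $\nu(N)+\mu$ for
$s\in W_N$. This proves (3) for $c(\uf)$.

\vspace{5pt}

{\em The density function}. Let $D_N$ be the piecewise linear function with the
value $\ell(R/I_N)_n/N^{d-1}$ at $n/N$. As $\nu(N)=O(N)$, the $D_N$ are supported
in a fixed interval $[0,\beta]$. For a nonzero linear form $y$, Koszul homology
with respect to $f_1^N,\ldots,f_r^N$ gives exact sequences
$$H_1(R/yR)_n\longrightarrow(R/I_N)_{n-1}\xrightarrow{\ y\ }(R/I_N)_n
\longrightarrow H_0(R/yR)_n.$$
The outer terms have dimension at most $r\max_{j\le n}\dim(R/yR)_j$, which is
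$O(N^{d-2})$ for $n\le\beta N$. Hence the $D_N$ are uniformly Lipschitz and
uniformly bounded. They differ from the step functions of the theorem by
$O(1/N)$, and
$$\int_0^xD_N=\ell\big(R/(I_N+\m^{\lceil xN\rceil})\big)/N^d+O(1/N).$$
By the Arzel\`a-Ascoli theorem it is enough to show that the right side converges
for each $x>0$.

Let $X=\Proj R$, let $U={\bf Spec}_X\bigoplus_{j\ge0}\sO_X(j)$ be the blow up of
the vertex of $\Spec R$, and let $E\subset U$ be the zero section. The functions
$f_1,\ldots,f_r$ and the canonical section of $\sO(E)$ form a Koszul datum on
$U$. For $v=(N,\ldots,N,n;0,\ldots,0)$, the complex $R\Gamma(U,K_v)$ is the
Koszul complex on $f_1^N,\ldots,f_r^N$ with coefficients in
$$R\Gamma(U,\sO_{nE})=\bigoplus_{0\le j<n}R\Gamma(X,\sO_X(j)).$$
By Serre's theorems, the cone of the natural map $R/\m^n\to R\Gamma(U,\sO_{nE})$
has cohomology of dimension bounded independently of $n$. Thus
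$h^0(v)=\ell(R/(I_N+\m^n))+O(1)$, and Theorem~\ref{t1} gives the required
convergence.\hfill$\Box$

\begin{rmk}\label{r1}
Let $\uf=x,y,x+y$ in a polynomial ring in two variables.

In characteristic $0$, multiplication by $(x+y)^N$ on $k[x,y]/(x^N,y^N)$ has
maximal rank in each degree ([St]). This gives $c(\uf)=3/2$ and $e(\uf)=3/4$,
while the generators $x,y$ of the same ideal give $2$ and $1$. So the invariants
depend on the generators, and the inequalities in Theorem~\ref{t2}~(3) can be
strict.

In characteristic $p>2$, the ideal $I_N$ has colength $N^2$ for $N=p^e$, and
colength $3N^2/4$ for $N=2p^e$. So Theorem~\ref{t1} is false in positive
characteristic, although its proof passes through positive characteristic.
\end{rmk}

\section{$F$-thresholds of reductions mod $p$}

Membership in a Frobenius closure, or in a tight closure ([BK]), can depend on
$p$. We use additional variables to turn one such membership into a large change
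of an $F$-threshold.

Let $g$ and $p$ be as in Theorem~\ref{t3}, and let $B=\F_p[x,y,z]/(g)$. The class
$[z^2/xy]$ spans $H^2_{\m}(B)_0=H^1(E_p,\sO)$. Its image under the $e$-th
Frobenius is $[z^{2q}/x^qy^q]$, where $q=p^e$. As $x,y$ is a regular sequence, we
have for every $e\ge1$
\begin{equation}\label{e6}
z^{2q}\in(x^q,y^q)\quad\Longleftrightarrow\quad E_p\mbox{ is supersingular}.
\end{equation}

\begin{notations}\label{n3}
Let $P=\F_p[w_1,\ldots,w_n]$. Let $\mathfrak b\subsetneq P$ be a graded ideal and
let $\omega$ be a form of positive degree, such that $P/(\mathfrak b,\omega)$ has
finite length. For $j=1,2$, let $\sigma_j$ be the top degree of
$P/(\mathfrak b,\omega^j)$. We put
$$T=B\otimes P,\qquad J=(x,\ y,\ \omega-z^2)+\mathfrak bT.$$
Fix an integer $h\ge1$. Give $x,y,z$ the weight $1$ and each $w_i$ the weight
$1/h$. Let $T_{\ge l}$ be the ideal spanned by the monomials of weight $\ge l$.
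\end{notations}

\begin{lemma}\label{l4}
Let $\mathfrak a$ be an ideal such that
$(x,y,w_1^h,\ldots,w_n^h)\subseteq\mathfrak a\subseteq T_{\ge1}$. Then
$$c^J(\mathfrak a)=\begin{cases}
\max\{2+(\sigma_1+n)/h,\ (\sigma_2+n)/h\}&\mbox{if $E_p$ is ordinary,}\\
2+(\sigma_1+n)/h&\mbox{if $E_p$ is supersingular.}\end{cases}$$
\end{lemma}
\begin{proof}
The ring $T$ is module finite over $\F_p[x,y,w_1^h,\ldots,w_n^h]$. So there is an
$l_0$ such that $T_{\ge l+l_0}\subseteq\mathfrak a^l\subseteq T_{\ge l}$ for all
$l$. Hence $c^J(\mathfrak a)=\lim_q\lambda(q)/q$, where $\lambda(q)$ is the
largest weight of a monomial outside $J^{[q]}$.

Let $q\ge p$ and $D=B/(x^q,y^q)$. The monomials $x^\alpha y^\beta z^\gamma$ with
$\alpha,\beta<q$ and $\gamma\le2$ form a basis of $D$. So $D_i\ne0$ exactly when
$0\le i\le2q$, and $D_{2q}$ is one dimensional. The element
$\varepsilon=z^{2q}\in D_{2q}$ kills $D_{>0}$.

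Let $\bar P_j=P/(\mathfrak b,\omega^j)^{[q]}$. The ring $P$ is free over $P^q$ on
the monomials with all exponents less than $q$. Therefore the top degree of
$\bar P_j$ is
$$q\sigma_j+n(q-1).$$
Note that $T/J^{[q]}$ is the cokernel of $1\otimes\omega^q-\varepsilon\otimes1$
on $D\otimes P/\mathfrak b^{[q]}$.

If $E_p$ is supersingular, then $\varepsilon=0$ by (\ref{e6}). So
$T/J^{[q]}=D\otimes\bar P_1$, and the formula follows.

If $E_p$ is ordinary, then $\varepsilon$ spans $D_{2q}$. As a module over
$\F_p[\varepsilon]$ we then have $D=\F_p[\varepsilon]\oplus D'$, where
$D'=\bigoplus_{0<i<2q}D_i$, $\varepsilon^2=0$ and $\varepsilon D'=0$. Hence
$$T/J^{[q]}\simeq\bar P_2\oplus(D'\otimes\bar P_1).$$
Let $u\in P$ be a monomial. We see that $u\notin J^{[q]}$ if and only if $u\ne0$
in $\bar P_2$. For $0<i<2q$ we have $B_iu\nsubseteq J^{[q]}$ if and only if
$u\ne0$ in $\bar P_1$. Finally $\varepsilon u$ corresponds to
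$\omega^qu\in\bar P_2$, which is nonzero only if $u\ne0$ in $\bar P_1$. This
gives the formula in the ordinary case.
\end{proof}

\noindent\underline{Proof of Theorem \ref{t3}}:\quad For Assertion (1) we apply
Lemma~\ref{l4} with $n=h=1$, $\mathfrak b=0$, $\omega=w^b$ and
$\mathfrak a=\m_p$. Here $\sigma_1=b-1$ and $\sigma_2=2b-1$.

For Assertion (2) we take
$$n=8a-3,\quad h=2,\quad\mathfrak b=(w_1^2,\ldots,w_n^2),\quad
\omega=(w_1+\cdots+w_n)^{4a-1}.$$
The form $\omega^2$ has degree $n+1$, so it lies in $\mathfrak b$ and
$\sigma_2=n$. By the hard Lefschetz theorem for $(\PP^1)^n$ (see [St]), the map
$$\omega:(P/\mathfrak b)_{2a-1}\longrightarrow(P/\mathfrak b)_{6a-2}$$
is bijective in characteristic $0$, and hence also for $p\gg0$. In the preceding
degree it is not surjective, since
$\binom n{2a-2}<\binom n{2a}=\binom n{6a-3}$. Thus $\sigma_1=6a-3$. We may apply
Lemma~\ref{l4} with $\mathfrak a=J$. It gives $c^J(J)=8a-3$ if $E_p$ is ordinary,
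and $c^J(J)=7a-1$ if $E_p$ is supersingular.

It remains to make $J$ a maximal ideal, by the standard device of passing to a
subring. Define $T_\Z$ and $J_\Z$ over $\Z$ by the same formulas, and put
$$R=\Z+J_\Z\subset T_\Z,\qquad\m=J_\Z.$$
The domain $T_\Z$ is module finite over $\Z[x,y,w_1^2,\ldots,w_n^2]\subseteq R$,
so $R$ is a finitely generated domain. The group $T_\Z/R$ is finitely generated.
Hence for $p\gg0$ we have $R_p=\F_p+J\subset T$ and $\m_p=J$. In particular
$\m_p^l=J^l$ for all $l\ge1$. The Frobenius power $\m_p^{[q]}$, taken in $R_p$,
satisfies
$$J\cdot J^{[q]}\subseteq\m_p^{[q]}\subseteq J^{[q]}.$$
So the largest $l$ with $\m_p^l\nsubseteq\m_p^{[q]}$ and the largest $l$ with
$J^l\nsubseteq J^{[q]}$ differ by at most one. Therefore
$c^{\m_p}(\m_p)=c^J(J)$, and this proves the theorem.\hfill$\Box$

\begin{rmk}\label{r2}
The two values in Theorem~\ref{t3} are distinct integers. So, whichever number
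one takes as the threshold in characteristic $0$, the Fermat cubic gives
infinitely many $p$ for which the $F$-threshold differs from that number and does
not have $p$ in its denominator. This is in contrast with the two dimensional
graded case in [T1].

One can also take for $E$ an elliptic curve over $\Q$ without complex
multiplication. Its supersingular primes have density zero, and there are
infinitely many of them by [E]. The $F$-thresholds are then constant on a set of
primes of density one, and still do not converge.
\end{rmk}

\end{document}
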